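\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bb}{\mathbb B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\sd}{\,\Delta\,}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title[The Riesz--Sobolev inequality up to the borderline]
{Stability of the Riesz--Sobolev Inequality\\ up to the Brunn--Minkowski Borderline}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimensions greater than $1$, the maximizers of the Riesz--Sobolev functional are homothetic ellipsoids when the measures of the three sets are strictly admissible, and arbitrary homothetic convex sets on the borderline of admissibility. For sets of comparable measures, we prove a sharpened inequality that holds uniformly through this transition, with optimal powers of the distance to the borderline. Its limiting cases include quadratic stability for the Brunn--Minkowski inequality and for the affine isoperimetric inequality.
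\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, and let $\bE=(E_1,E_2,E_3)$ be a triple of measurable subsets of $\R^d$ with positive finite measures. Let $E_j^\star$ be the ball centered at $0$ with the measure of $E_j$, and let $r_j$ be its radius. The functional
\[
\Phi(\bE)=\int_{E_3}\one_{E_1}*\one_{E_2}
\]
satisfies $\Phi(\bE)\le\Phi(\bE^\star)$, by the inequality of Riesz \cite{riesz} and Sobolev \cite{sobolev}. Our aim is to bound the deficit from below, uniformly as the measures approach the boundary of the admissible range.

After reflecting, permuting and dilating the sets, we may assume that $r_1,r_2\le r_3$ and $r_1+r_2=1$. The triple is admissible if
\begin{equation}\label{eq:norm}
r_3=1-\rho\quad\text{with }\rho\ge0,
\end{equation}
and strictly admissible if $\rho>0$. Burchard \cite{burchard} proved that maximizers are homothetic ellipsoids if $\rho>0$, and arbitrary homothetic convex sets if $\rho=0$.

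Two separate stability theories correspond to these two cases. The first measures the distance to ellipsoids,
\[
\delta(\bE)=\inf_{\psi\in\operatorname{Sl}(d),\ v_1+v_2=v_3}\ \max_j\,|E_j\sd(\psi(E_j^\star)+v_j)|.
\]
Christ \cite{christRS} proved that the deficit is at least $c\,\delta(\bE)^2$ when $\rho$, $r_1$ and $r_2$ are bounded below. Christ and O'Neill \cite{CO} extended this to strictly admissible Rogers--Brascamp--Lieb--Luttinger functionals. In both papers the constant depends on $\rho$ in an unspecified way, and the borderline is left aside.

The second theory concerns the Brunn--Minkowski inequality, and measures the failure of homothety,
\[
\alpha(\bE)=\inf_{v\in\R^d}|r_1^{-1}E_1\sd(r_2^{-1}E_2+v)|.
\]
After work of Figalli, Maggi and Pratelli \cite{FMP}, Christ \cite{christBM}, and Figalli and Jerison \cite{FJ}, among others, the sharp quadratic estimate for measurable sets was proved by Figalli, van Hintum and Tiba \cite{FHT,FHT2}. Their hypothesis concerns the whole sumset, and allows no exceptional pairs of summands.

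Our main result joins the two theories.

\begin{theorem}[Stability up to the borderline]\label{thm:main}
For $d\ge2$ and $\tau>0$ there exists $c>0$ with the following property. If $\tau\le r_1,r_2\le r_3$, $r_1+r_2=1$, and \eqref{eq:norm} holds, then with $\delta=\delta(\bE)$ and $\alpha=\alpha(\bE)$,
\begin{equation}\label{eq:main}
\Phi(\bE^\star)-\Phi(\bE)\ \ge\ c\,\rho^{(d+3)/2}\,\delta^2+c\,(\rho+\alpha^2)^{(d+1)/2}\,\alpha^2 .
\end{equation}
\end{theorem}

None of the exponents can be lowered. A form of the theorem for truncated convolutions is Theorem~\ref{thm:second} below. Letting $\rho\to0$ there, the leading order gives quadratic stability for the Brunn--Minkowski inequality, and the next order gives quadratic stability for the affine isoperimetric inequality. The proof of Theorem~\ref{thm:main} uses no stability theorem for the Brunn--Minkowski inequality, so it supplies a new proof of the quadratic bound for $\alpha$ in \cite{FHT}. Our constants come from compactness and depend on $\tau$. We do not recover the optimal dependence on $r_1/r_2$ obtained in \cite{FHT}.

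The perturbation expansion of \cite{christRS,CO} is not available here, since its remainders are negligible only when $\delta$ is small relative to $\rho$. We replace it by an energy inequality of Caccioppoli type, valid near every convex body and exact for balls. It yields compactness for $\one_{E_1}$ and $\one_{E_2}$, and for their difference after rescaling, each at its natural size. Weak limits are then identified by slicing, in the manner of Knothe \cite{knothe}, and by Steiner symmetrization. From \cite{christRS,CO} we take the use of a monotone flow, the balancing of low spherical harmonics, and the idea of detecting the higher ones by Steiner symmetrization. The reduction to sets trapped between two dilates of a convex body has counterparts in \cite{christRS,FHT}.

Related work includes that of Frank and Lieb \cite{FL}, who treat densities with $\rho$ bounded below, and of Carlen and Maggi \cite{CM}, who treat strictly decreasing kernels. For $d=1$ the two classes of maximizers coincide. Inverse theorems on the line and in $\mathbb Z$ are in \cite{christ1d,SX}.

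\section{Normalizations, distances, and second main theorem}

Fix $p,q\ge\tau$ with $p+q=1$. Constants, including those implicit in $\lesssim$ and $\asymp$, depend only on $d$ and $\tau$ unless stated otherwise. In arguments by contradiction $p$ may vary along the sequence. The closed unit ball is $\bb$, its measure is $\omega$, and $\bb_\rho=(1-\rho)\bb$.

For measurable sets $A,B,S$ define
\begin{gather*}
\phi_{A,B}(z)=|\{w: z+qw\in A,\ z-pw\in B\}|=(pq)^{-d}\,\one_{pA}*\one_{qB}(z),\\
N(A,B,S)=|\{(x,y)\in A\times B: px+qy\notin S\}|=\int_{S^c}\phi_{A,B},\\
\cF_t(A,B,S)=t|S|+N(A,B,S),\qquad
\Lambda_t(A,B)=\min_S\cF_t=\int\min(\phi_{A,B},t).
\end{gather*}
The same notation is used in lower dimensions. For small $\rho>0$, let $t=t(\rho)$ be the value of $\phi_{\bb,\bb}$ on $\partial\bb_\rho$. It is the volume of a lens of thickness $\asymp\rho$ and width $\asymp\sqrt\rho$. With $\Lambda^\star=\Lambda_t(\bb,\bb)=\cF_t(\bb,\bb,\bb_\rho)$,
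\begin{equation}\label{eq:t}
t\asymp\rho^{(d+1)/2},\qquad t(\omega-C\rho)\le\Lambda^\star\le t\omega .
\end{equation}

\begin{definition}
A triple $(A,B,S)$ is a \emph{$\gamma$--near maximizer} if
\[
\big||A|-\omega\big|+\big||B|-\omega\big|\le\gamma\qquad\text{and}\qquad\cF_t(A,B,S)\le\Lambda^\star+\gamma t .
\]
\end{definition}

This property is invariant under the diagonal action of $\operatorname{Sl}(d)$ and under translation by $(v_1,v_2,pv_1+qv_2)$. We call these maps symmetries.

\begin{definition}
Let $K$ range over convex bodies of measure $\omega$, and $\mathcal E$ over ellipsoids of measure $\omega$. Put
\[
\alpha=\inf_v|A\sd(B+v)|,\quad
\beta=\inf_{K,v}\big(|A\sd K|+|(B+v)\sd K|\big),\quad
\delta(A)=\inf_{\mathcal E}|A\sd\mathcal E| .
\]
Let $\delta(A,B,S)$ be the infimum of $|A'\sd\bb|+|B'\sd\bb|+|S'\sd\bb_\rho|$ over the images $(A',B',S')$ of $(A,B,S)$ under symmetries.
\end{definition}

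\begin{theorem}[Truncated convolutions]\label{thm:second}
There is $\rho_0>0$ such that if $0<\rho\le\rho_0$, $|A|=|B|=\omega$, and $(A,B,S)$ is a $\gamma$--near maximizer, then
\[
\alpha^2+\rho\,\delta(A,B,S)^2\lesssim\gamma\qquad\text{and}\qquad\beta^2\lesssim\gamma+\rho .
\]
In particular,
\begin{equation}\label{eq:second}
\int\min(\phi_{A,B},t)\ \ge\ \int\min(\phi_{\bb,\bb},t)+c\,t\,\big(\alpha^2+t^{2/(d+1)}\delta(A)^2\big).
\end{equation}
\end{theorem}

Only the bound for $\beta$ relies on \cite{FHT}, and it is used nowhere else.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\rho\ge\rho_0$, then $\bE$ is strictly admissible with constants depending only on $d,\tau$. The main theorem of \cite{christRS} bounds the deficit below by $c\delta^2$, and $\alpha\lesssim\delta\lesssim1$.

Let $\rho<\rho_0$. Put $p=r_1$, $q=r_2$ and $(A,B,S)=(E_1/p,E_2/q,E_3)$. The deficit equals $(pq)^d\mathcal D$, where $\mathcal D=N(A,B,S)-N(\bb,\bb,\bb_\rho)$. For $\rho>0$, Theorem~\ref{thm:second} with $\gamma=\mathcal D/t$ gives
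\[
\mathcal D\gtrsim\rho^{(d+3)/2}\delta^2+\rho^{(d+1)/2}\alpha^2 .
\]
Since $|S|\le\omega$, the triple is also a near maximizer for any other parameter $\rho'\in(0,\rho_0]$, with $\gamma=N(A,B,S)/t(\rho')+C\rho'$. The choice $\rho'=c\alpha^2$ gives $N(A,B,S)\gtrsim\alpha^{d+3}$. As $N(\bb,\bb,\bb_\rho)\lesssim\rho^{(d+3)/2}$, we get $\mathcal D\gtrsim\alpha^{d+3}$ whenever $\alpha^2\ge C\rho$.
\end{proof}

To see that \eqref{eq:main} is sharp, first let $A=B$ be a fixed smooth, positively curved convex body other than an ellipsoid, and let $S=(1-\rho)A$. Then $\delta\asymp1$ and $\mathcal D\le N\lesssim\rho^{(d+3)/2}$. Next let $A=\bb$, and let $B$ be an ellipsoid of measure $\omega$ with small $\alpha$. Then $|pA+qB|=\omega+O(\alpha^2)$. If $S$ is the dilate of $pA+qB$ with measure $|\bb_\rho|$, then $\mathcal D\lesssim(\rho+\alpha^2)^{(d+3)/2}$. Thus the second term has the right order whenever $\alpha^2\gtrsim\rho$. The exponent of $\delta$ is optimal already for fixed $\rho$ \cite{christRS}.

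\begin{corollary}
If $|A|=|B|=\omega$, then $|pA+qB|\ge\omega+c\alpha^2$. If $K$ is a smooth, positively curved convex body of measure $\omega$, with Gauss curvature $\varkappa$, then its affine surface area $\Omega(K)=\int_{\partial K}\varkappa^{1/(d+1)}$ satisfies $\Omega(K)\le\Omega(\bb)-c\,\delta(K)^2$.
\end{corollary}

\begin{proof}
Let $t\to0$ in \eqref{eq:second}. For the first claim use $\Lambda_t(A,B)\le t|pA+qB|$. For the second take $p=q$. At small depth $s$ below a boundary point, $\phi_{K,K}\sim c_d\varkappa^{-1/2}s^{(d+1)/2}$. Hence $t\omega-\Lambda_t(K,K)\sim c_d'\,\Omega(K)\,t^{1+2/(d+1)}$.
\end{proof}

The link between convolutions and affine surface area is due to Schmuckenschl\"ager \cite{schm}. A stability estimate for $\Omega$ with a larger exponent was proved by B\"or\"oczky \cite{bor}.

\section{Three reductions}

\subsection{Comparison with balls}

\begin{lemma}\label{lem:balls}
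Let $k\ge1$, and let $m_1,m_2$ range over a compact subset of $(0,\infty)$, on which constants may depend. Let $\Lambda_s(m_1,m_2)$ be the value of $\Lambda_s$ for balls in $\R^k$ with these measures. If $A,B,S\subset\R^k$, $|A|=m_1$ and $|B|=m_2$, then for all $s>0$,
\[
\cF_s(A,B,S)\ge\Lambda_s(m_1,m_2)\ge s\big((pm_1^{1/k}+qm_2^{1/k})^k-Cs^{2/(k+1)}\big).
\]
For small $s$, $\partial\Lambda_s/\partial m_i\asymp s$.
\end{lemma}

\begin{proof}
The first inequality is that of Riesz and Sobolev. For centered balls, $\phi$ is radially nonincreasing, and is $\asymp\sigma^{(k+1)/2}$ at small depth $\sigma$ inside $pA+qB$. So the optimal $S=\{\phi>s\}$ omits a layer of thickness $\asymp s^{2/(k+1)}$, which gives the second inequality. Finally, $\partial\Lambda_s/\partial m_1=|\{y\in B:px+qy\notin S\}|$ for $x\in\partial A$. This is the volume of a crescent of thickness $\asymp s^{2/(k+1)}$, hence is $\asymp s$.
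\end{proof}

\subsection{Monotonicity}
By approximation in $L^1$, it suffices to prove Theorem~\ref{thm:second} for bounded sets and $\gamma>0$. We may assume that $\gamma$ is small. The following is proved in \cite[\S3]{christRS}, for the triple $(pA,qB,-S)$.

\begin{lemma}\label{lem:flow}
Any triple of bounded sets can be joined to $(A^\star,B^\star,S^\star)$ by a path that is continuous in $L^1$, preserves the three measures, and along which $N$ is nonincreasing.
\end{lemma}

There is also monotonicity in the parameter. Since $\cF_t/t$ is nonincreasing in $t$, \eqref{eq:t} shows that a $\gamma$--near maximizer for $\rho$ is a $(\gamma+C\rho')$--near maximizer for any small $\rho'\ge\rho$.

\subsection{Reduction to a boundary layer}
Call a convex body $K$ \emph{normalized} if $|K|=\omega$ and $d^{-1}\bb\subset K\subset d\bb$. By John's theorem, any convex body of measure $\omega$ has a normalized affine image. Write $K_s=(1+s)K$. A triple is \emph{$\kappa$--close} to $K$ if each of its sets contains $K_{-\kappa}$ and lies in $K_\kappa$.

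\begin{lemma}\label{lem:trim}
For each $\kappa\in(0,1)$ there is $\varepsilon>0$ with the following property. Let $K$ be normalized, let $(A,B,S)$ be a $\gamma$--near maximizer with $|A|=|B|=\omega$, and suppose $|A\sd K|+|B\sd K|+\gamma+\rho\le\varepsilon$. Then changing the sets by measure at most $C\gamma$ produces a $C\gamma$--near maximizer that is $\kappa$--close to $K$. Here $C$ is independent of $\kappa$.
\end{lemma}

\begin{proof}
We have $N\lesssim t$, $|S|\le\omega+\gamma$ and $\phi_{A,B}\ge\phi_{K,K}-C\varepsilon$. Hence $|S\sd K|\to0$ as $\varepsilon\to0$. Put $s=\tau\kappa/2$ and
\[
A'=(A\cap K_s)\cup K_{-\kappa},\quad B'=(B\cap K_s)\cup K_{-\kappa},\quad S'=(S\cap K_s)\cup K_{-s}.
\]
Both $pK_{-\kappa}+qK_s$ and $pK_s+qK_{-\kappa}$ lie in $K_{-s}$. So every pair counted by $N(A',B',S')$ is counted by $N(A,B,S)$.

If $x\notin K_s$, then $px+qy\notin K$ for all $y$ in a cap of $K$ of measure $\gtrsim s^d$. For small $\varepsilon$ it follows that $|\{y\in B:px+qy\notin S\}|\gtrsim s^d$. The same holds with $A$ and $B$ exchanged, and $\phi_{A,B}\gtrsim s^d$ on $K_{-s}$. Therefore $N$ decreases by at least $cs^dm$, where
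\[
m=|A\setminus K_s|+|B\setminus K_s|+|K_{-s}\setminus S| .
\]
With $m'=|K_{-\kappa}\setminus A|+|K_{-\kappa}\setminus B|$, Lemma~\ref{lem:balls} gives
\[
\Lambda^\star-Ctm+ctm'\le\cF_t(A',B',S')\le\Lambda^\star+\gamma t-cs^dm+tm-t|S\setminus K_s| .
\]
Once $t$ is small compared with $s^d$, this yields $m+m'+|S\setminus K_s|\lesssim\gamma$ and the claim.
\end{proof}

\section{An energy inequality on fibers}\label{sec:energy}

In this section and the next, $(A,B,S)$ is a $\gamma$--near maximizer that is $\kappa$--close to a normalized body $K$. We assume $\gamma\le1$, $\rho\le\kappa^2$ and $\kappa\le\kappa_0$, where $\kappa_0$ is a small constant. Put $n=d-1$.

\subsection{One dimension}
Call $I\subset\R$ \emph{semi-infinite} if it differs from $(-\infty,0]$ by a bounded set. Its \emph{height} is $f=\int(\one_I-\one_{(-\infty,0]})$. Put $m(I)=|I\sd(-\infty,f]|$ and
\[
\Gamma_\lambda(I)=\int_{I^c}\min\big(\lambda,|I\cap(s,\infty)|\big)\,ds .
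\]
The point of $I$ that has measure $\sigma$ of $I$ above it equals $f-\sigma$ plus the measure of $I^c$ below it. Hence, if $I'$ is the uppermost part of $I$ with measure $\lambda$,
\begin{equation}\label{eq:top}
\int_{I'}s\,ds=\lambda f-\tfrac12\lambda^2+\Gamma_\lambda(I).
\end{equation}
It follows that $\Gamma_\infty(I)=\int_{I\sd(-\infty,f]}|s-f|\,ds$. The part of $I^c$ below $f$ shows that $\Gamma_\lambda(I)\gtrsim m(I)\min(\lambda,m(I))$.

The next lemma adds a remainder to a half-line form of the inequalities of Riesz and Pollard \cite{pollard}.

\begin{lemma}\label{lem:1d}
Let $I,J,L$ be semi-infinite with heights $f,g,h$, and put $\ell=(pf+qg-h)/(pq)$. For $\lambda\ge0$,
\[
N(I,J,L)-pq\big(\lambda\ell-\tfrac12\lambda^2\big)\gtrsim\Gamma_\lambda(I)+\Gamma_\lambda(J)+\Gamma_\lambda(-L^c).
\]
In particular $N(I,J,L)\ge\frac12pq\,\ell_+^2$, with equality for half-lines.
\end{lemma}

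\begin{proof}
The quantity $pqN$ is the measure of the set of solutions of $s_1+s_2+s_3=0$ in $pI\times qJ\times(-L^c)$. For fixed $s_1$, the solutions have measure $|(s_1+qJ)\setminus L|\ge s_1+qg-h$. Integrate over the uppermost part of $pI$ with measure $pq\lambda$, and use \eqref{eq:top}. This gives the bound with $\Gamma_\lambda(I)$. The three sets are semi-infinite and play symmetric roles.
\end{proof}

\subsection{The energy}
Fix a small constant $R_0$. For $u\in S^{d-1}$ let $D_R=\{z\in u^\perp:|z|\le R\}$. From now on $z\in D_{4R_0}$, $w\in D_{R_0}$, and
\[
x=z+qw,\qquad y=z-pw .
\]
Points of $\R^d$ are written $\bx$. Let $A_x=(-\infty,0]\cup\{s>0:x+su\in A\}$, and define $B_y,S_z$ likewise. Their heights are $f(x),g(y),h(z)$, which define $\ell(z,w)$ as above. Dependence on $u$ is usually suppressed.

Over $D_{5R_0}$, the top of $K$ is the graph of a Lipschitz function $f_K\asymp1$. Each fiber agrees with $(-\infty,f_K]$ outside an $O(\kappa)$--neighborhood of $f_K$. So for small $R_0$ and $\kappa_0$, every pair counted by $N(A_x,B_y,S_z)$ has two positive entries. The appended half-lines create no new pairs.

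Let $f_0,h_0,\ell_0$ be the same quantities for $(\bb,\bb,\bb_\rho)$, and put $\lambda=(\ell_0)_+$. Then $\ell_0$ is the difference of a term $\asymp\rho$ and a nonnegative term $\asymp|w|^2$. Hence there are $r=c\sqrt\rho$ and $C_1\ge1$ such that $\lambda\lesssim\rho$, $\lambda\asymp\rho$ for $|w|\le20r$, and $\lambda=0$ for $|w|>C_1r$. By the definition of $t$,
\begin{equation}\label{eq:lambda}
\int\lambda(z,w)\,dw=t\asymp r^{n+2}\quad\text{for every }z .
\end{equation}
Define $F=f-f_0$, $G=g-f_0$, $H=h-h_0$, and
\begin{gather*}
k_w(z)=F(x)-G(y),\qquad U(z,w)=pF(x)+qG(y)-H(z)=pq(\ell-\ell_0),\\
e(z,w)=N(A_x,B_y,S_z)-pq\big(\lambda\ell-\tfrac12\lambda^2\big),\\
W_u(R)=\frac1t\int_{D_R}\int_{D_{R_0}}e\,dw\,dz,\qquad W(R)=\int_{S^{d-1}}W_u(R)\,du .
\end{gather*}
Lemma~\ref{lem:1d} gives $e\ge\frac12pq(\ell_+-\lambda)^2+pq\lambda\ell_-$. Together with its remainder terms, this yields
\begin{gather}
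U\le C(\sqrt e+|w|^2),\qquad |U|+|k_w|\lesssim\kappa+|w|,\label{eq:far}\\
|U|+m(A_x)+m(B_y)+m(S_z)\lesssim\sqrt e+e/\lambda\quad\text{where }\lambda>0,\label{eq:near}\\
\lambda\,\Gamma_\infty(A_x)+\lambda\,\Gamma_\infty(B_y)\lesssim\kappa e .\label{eq:fuzz}
\end{gather}
The second bound in \eqref{eq:far} comes from $\kappa$--closeness. For \eqref{eq:fuzz}, note that both arguments of the minimum in $\Gamma_\lambda$ are $O(\kappa)$.

We also use a version of polar coordinates. Let $\varpi_z(s)=s(s^2+|z|^2)^{(d-2)/2}$. If an integrable function $\varphi$ vanishes on $\sigma\bb$, then by rotation invariance,
\begin{equation}\label{eq:polar}
\int_{\R^d}\varphi=\int_{S^{d-1}}\ \avg_{z\in u^\perp,\,|z|=\sigma}\ \int_0^\infty\varphi(z+su)\,\varpi_z(s)\,ds\,du .
\end{equation}

\begin{lemma}\label{lem:energy}
For $R_0\le R\le4R_0$,
\[
W(R)\lesssim\gamma+\frac1t\int_{S^{d-1}}\int_{D_R}\int\lambda\,\big[k_w(z)^2+\rho F(x)^2+\rho G(y)^2\big]\,dw\,dz\,du .
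\]
\end{lemma}

\begin{proof}
Write $\cF_t=\int(t\one_S+\one_{S^c}\phi_{A,B})$. Put $\phi_w=\phi_{A_x,B_y}$ and $M=pf(x)+qg(y)$, and let $\phi^\circ(s)=(M-s)_+/(pq)$. By \eqref{eq:lambda} and Fubini's theorem,
\[
\int_0^\infty(t\one_S+\one_{S^c}\phi_{A,B})(z+su)\,\varpi_z\,ds
\ge\int_{D_{R_0}}\int_0^\infty(\lambda\one_{S_z}+\one_{S_z^c}\phi_w)\,\varpi_z\,ds\,dw .
\]
For $\sigma>0$ let $h_\sigma$ be the height of $S_z\cup(-\infty,\sigma]$. Lemma~\ref{lem:1d} for this set gives
\[
\int_\sigma^\infty(\lambda\one_{S_z}+\one_{S_z^c}\phi_w)\ge\lambda(h_\sigma-\sigma)+\int_{h_\sigma}^\infty\phi^\circ\ge\int_\sigma^\infty\min(\lambda,\phi^\circ).
\]
For $\sigma\le1/(4d)$ the two ends of this chain differ by exactly $e$. Integrating against $\varpi_z'(\sigma)\ge0$, we obtain
\[
\int_0^\infty(\lambda\one_{S_z}+\one_{S_z^c}\phi_w)\,\varpi_z\,ds\ge ce+\frac1d\int_0^\lambda(\Psi-|z|^d)\,d\sigma,
\]
where $\Psi=((M-pq\sigma)^2+|z|^2)^{d/2}$. For $(\bb,\bb,\bb_\rho)$ we have $e=0$, and all these inequalities are equalities.

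Regard $\Psi$ as a smooth function of $z,w,\sigma$ and of
\[
\xi=(f(x)^2+|x|^2)^{d/2}-1,\qquad\zeta=(g(y)^2+|y|^2)^{d/2}-1 .
\]
Apply \eqref{eq:polar} to the difference of the integrands for the two triples, and average over $z\in D_R$. This gives
\begin{equation}\label{eq:pre}
tW(R)\le C\gamma t-c_R\iiint\int_0^\lambda\big(\Psi(\xi,\zeta)-\Psi(0,0)\big)\,d\sigma\,dw\,dz\,du,
\end{equation}
with $c_R\asymp1$.

When $\sigma=0$, the function $\Psi-1-p\xi-q\zeta$ vanishes to second order on $\{\xi=\zeta,\ w=0\}$. In general it is therefore a quadratic form in $(\xi-\zeta,w)$ with smooth coefficients, plus $\sigma$ times a smooth function. In \eqref{eq:pre} we have $\sigma+|w|^2\lesssim\rho$. So Taylor's formula along the segment from $(0,0)$ to $(\xi,\zeta)$ gives
\[
\Psi(\xi,\zeta)-\Psi(0,0)=\Psi_\xi(0,0)\,\xi+\Psi_\zeta(0,0)\,\zeta+O\big((\xi-\zeta)^2+\rho\xi^2+\rho\zeta^2\big).
\]
Since $|\xi|\lesssim|F|$, $|\zeta|\lesssim|G|$ and $|\xi-\zeta|\lesssim|k_w|+|w||G|$, the error term has the required form.

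Consider the term linear in $\xi$. After integration in $\sigma$ and $y$, its coefficient depends only on $|x|$, by $O(d)$--invariance, and is $O(\int\lambda\one_{D_R}(z)\,dy)$. For each fixed value of $|x|$, \eqref{eq:polar} applied to $\one_A-\one_\bb$ gives
\[
|A|-\omega=\int\avg_x\big(\xi/d+O(\Gamma_\infty(A_x))\big)\,du .
\]
By \eqref{eq:fuzz}, this linear term contributes $O(\gamma t+\kappa tW(R))$ to \eqref{eq:pre}. So does the term linear in $\zeta$. For small $\kappa_0$ the multiple of $W(R)$ is absorbed.
\end{proof}

\section{Compactness}

The right side of Lemma~\ref{lem:energy} involves $L^2$ norms, while the theorem concerns $L^1$ norms. The next lemma allows us to pass from the one to the other. Write $\Delta_v\varphi=\varphi(\cdot+v)-\varphi$, and let $C_2$ be a large constant.

\begin{lemma}\label{lem:compact}
Let $R_0\le R<R'\le4R_0$ and $\theta=R'-R\ge C_2r$. For all $u$, all $|w|\le C_1r$, and all $v\in D_{\theta/10}$,
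\[
\|\Delta_vk_w\|_{L^2(D_R)}^2\lesssim\big(\sqrt\kappa+|v|\theta^{-2}\big)\,W_u(R').
\]
\end{lemma}

\begin{proof}
Write $z=(z_1,z'')$ and $w=(w_1,w'')$, with the first coordinate in the direction of $v$. Freeze $z''$ and $w''$, with $|w''|\le r$, so that $F,G,H$ become functions of one variable. Let $I_0=\{z_1:|z|\le R+\theta/4\}$, and let $I_1,I_2$ be its neighborhoods of radii $\theta/5$ and $\theta/2$. Put $V=r^{-3}\int_{I_2}\int e\,dw_1\,dz_1$. We first show that
\begin{equation}\label{eq:line}
\|\Delta_vk_w\|^2_{L^2(I_0)}\lesssim(\sqrt\kappa+|v|\theta^{-2})\,V\qquad\text{for }|w_1|\le r .
\end{equation}
If $V\ge\kappa$, this follows from $|k_w|\lesssim\kappa$. Otherwise put $\mu=\max(r,\theta\sqrt V)$, so that $\mu\le\theta/100$ and $\mu\lesssim\sqrt\kappa$. Let
\[
\cU_j=\mu^{-1}\int_{|w_1|\le10\mu}\int_{I_1}|U|^j\,dz_1\,dw_1 .
\]

\emph{Step 1: $\cU_1\lesssim\mu\theta^{-1}\sqrt V$ and $\cU_2\lesssim\sqrt\kappa\,V$.}
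By \eqref{eq:near} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:nearline}
r^{-1}\int_{|w_1|\le10r}\int_{I_2}|U|\lesssim r\sqrt V+V .
\end{equation}
If $\mu=r$, then $\sqrt V\le r/\theta$, and \eqref{eq:nearline} is the bound for $\cU_1$. In that case $U^2\lesssim e+\kappa e/\rho$ by \eqref{eq:far} and \eqref{eq:near}, which bounds $\cU_2$.

Suppose $\mu=\theta\sqrt V>r$. By \eqref{eq:far}, $U_+\lesssim\mu^2+e/r^2$ for $|w_1|\le10\mu$. So the average of $\int_{I_2}U_+$ over these $w_1$ is $O(V)$. Take a cutoff $\chi$ supported in $I_2$, equal to $1$ on $I_1$, with $|\chi''|\lesssim\theta^{-2}$. The function $w_1\mapsto\int\chi U\,dz_1$ has second derivative $O(\theta^{-2})$, because $F,G$ are bounded and the translations can be moved onto $\chi$. Its averages over $|w_1|\le10\mu$ and over $|w_1|\le10r$ therefore differ by $O(\mu^2\theta^{-2})=O(V)$. The latter average is $O(V)$ by \eqref{eq:nearline}. Since $|U|=2U_+-U$, we get $\cU_1\lesssim V=\mu\theta^{-1}\sqrt V$. Then $\cU_2\lesssim(\kappa+\mu)\cU_1\lesssim\sqrt\kappa\,V$.

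\emph{Step 2: proof of \eqref{eq:line}.}
Regard $U=pF(x)+qG(y)-H(px+qy)$ as a function of two real variables $x,y$. Let a bar denote convolution, in each variable, with an even mollifier supported in $[-\tau\mu,\tau\mu]$. Then
\[
(q\partial_x-p\partial_y)\bar U=pq\,\big(\bar F'(x)-\bar G'(y)\big).
\]
Hence $\bar k_w=\bar F(x)-\bar G(y)$, as a function of $z_1$, satisfies $\|\bar k_w'\|_1\lesssim\cU_1/\mu$ on the $|v|$--neighborhood of $I_0$. Consequently
\[
\|\Delta_v\bar k_w\|_2^2\le\|\Delta_v\bar k_w\|_\infty\|\Delta_v\bar k_w\|_1\lesssim|v|(\cU_1/\mu)^2 .
\]
Next, with $y'=y+ps/q$,
\begin{multline*}
p\big(F(x+s)+F(x-s)-2F(x)\big)\\
=U(x+s,y)-U(x,y')+U(x-s,y')-U(x,y).
\end{multline*}
Average over $|y-x|\le\mu$, and over $s$ against the mollifier. This gives $\|F-\bar F\|_2^2\lesssim\cU_2$ on the set where it is needed, and the same holds for $G$. With Step 1, \eqref{eq:line} follows.

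\emph{Step 3.}
Integrate \eqref{eq:line} in $z''$ and average in $w$. By \eqref{eq:lambda}, the asserted bound holds on $D_{R+\theta/4}$ on average over $w\in D_r$. Now fix $|w|\le C_1r$. Join $x_0=x$ to $x_{2l+1}=y$, with $1\le l\lesssim1$, through independent random points $x_1,\dots,x_{2l}$. Take these uniformly distributed in balls of radius $r/4$, whose centers divide $[x,y]$ into steps of length at most $r/4$. Then
\[
F(x)-G(y)=\sum_{i=0}^l\big(F(x_{2i})-G(x_{2i+1})\big)-\sum_{i=1}^l\big(F(x_{2i})-G(x_{2i-1})\big).
\]
As a function of $z$, each term is a translate by $O(r)$ of some $k_{w'}$, where $w'$ has density $O(r^{-n})$ on $D_r$. Apply $\Delta_v$ and take expectations.
\end{proof}

Put $a=|A\sd B|$. Put $b=|A\sd\bb|+|B\sd\bb|$ if $K=\bb$, and $b=1$ otherwise. Let
\[
X=\gamma+a^2+\rho b^2 ,
\]
and let $\psi_\sigma$ be a radial mollifier on $u^\perp$ supported in $D_\sigma$.

\begin{proposition}\label{prop:cacc}
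We have $W(3R_0)\lesssim X$. For $\sigma>0$ and $v\in\R^d$ smaller than a constant,
\begin{align}
|A\sd B|&\lesssim\int\|(F-G)*\psi_\sigma\|_{L^1(D_{R_0})}du+(\kappa^{1/4}+\sqrt\sigma+\sqrt X)\sqrt X,\label{eq:AB}\\
|A\sd\bb|&\lesssim\int\|F*\psi_\sigma\|_{L^1(D_{R_0})}du+(1+\sigma/r)\sqrt X,\label{eq:Aball}\\
|A\sd(A+v)|&\lesssim|v|+(1+|v|/r)\sqrt X,\label{eq:transl}
\end{align}
and \eqref{eq:transl} also holds for $B$. If $K=\bb$, then $|S\sd\bb_\rho|\lesssim b+\sqrt\gamma$.
\end{proposition}

\begin{proof}
Let $b'=b+|S\sd\bb_\rho|$ if $K=\bb$, and $b'=1$ otherwise. Define $X'$ as $X$, with $b'$ in place of $b$. For each $u$ we have $\|F-G\|_1\le a$ and $\|F\|_1+\|G\|_1+\|H\|_1\lesssim b'$.

We begin with the crude bound
\begin{equation}\label{eq:crude}
W(4R_0)\lesssim r^{-d-1}X' .
\end{equation}
If $K\ne\bb$, this is clear from Lemma~\ref{lem:energy}. If $K=\bb$, then $|F|\lesssim\kappa$. Use $pF^2\le|F|(|U|+|G|+|H|)$ and $\lambda|F||U|\lesssim\lambda|F|\sqrt e+\kappa e$, which follows from \eqref{eq:near}. These give
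\[
\iint\lambda F^2\,dw\,dz\lesssim\rho b'^2+\kappa\iint e\,dw\,dz ,
\]
and likewise for $G$. Insert this in Lemma~\ref{lem:energy} and absorb the last term.

Let $Y_u(R)=\sup_{|w|\le C_1r}\|k_w\|^2_{L^2(D_R)}$. We have $|k_w*\psi_\sigma|\lesssim\sigma^{-d}(a+rb')$. So for $\sigma\le\theta/10$, Lemma~\ref{lem:compact} gives
\begin{equation}\label{eq:Y}
Y_u(R)\lesssim(\sqrt\kappa+\sigma\theta^{-2})W_u(R')+\sigma^{-2d}X' .
\end{equation}
For $|w|\le r$, each of $\Delta_wF$ and $\Delta_wG$ is a difference of translates of $k_0$ and $k_{\pm w}$. By telescoping,
\begin{equation}\label{eq:tele}
\|\Delta_vF\|^2_{L^2(D_R)}+\|\Delta_vG\|^2_{L^2(D_R)}\lesssim(1+|v|/r)^2\,Y_u(R+|v|+2r).
\end{equation}
Comparing $F$ with $F*\psi_\sigma$, we get $\rho\|F\|^2_{L^2(D_{R+C_1r})}\lesssim Y_u(R+\theta/2)+\sigma^{-2d}X'$, and likewise for $G$.

Insert these bounds in Lemma~\ref{lem:energy}, with $\sigma=c\theta^2$. If $c$ and $\kappa_0$ are small, then
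\[
W(R)\le2^{-4d-1}W(R')+C\theta^{-4d}X'\qquad\text{whenever }\theta\ge2C_2r .
\]
As in \cite{giaquinta}, iterate this along $R_j=(4-2^{-j})R_0$, $j\ge0$, stopping when $2^{-j}\asymp r$. With \eqref{eq:crude}, the result is
\[
W(3R_0)\lesssim X'+r^{4d+1}W(4R_0)\lesssim X' .
\]
By \eqref{eq:Y}, also $\int Y_u(5R_0/2)\,du\lesssim X'$.

By \eqref{eq:polar}, each symmetric difference in the statement is bounded by a constant times the corresponding fiberwise difference, integrated over $D_{R_0}$ and over $u$. Average \eqref{eq:near} over $|w|\le r$. This shows that replacing all fibers by half-lines of the same heights costs $O(\sqrt{\rho X'}+X')$, and that the mean of $|U|$ obeys the same bound.

If $K=\bb$, the inequality $|H|\le|F|+|G|+|U|$ now gives
\[
b'\lesssim b+\sqrt{X'}\lesssim b+\sqrt\gamma+\sqrt\rho\,b' .
\]
This proves the last assertion, and shows that $X'\lesssim X$. Finally \eqref{eq:AB} follows from Lemma~\ref{lem:compact} with $w=0$, while \eqref{eq:Aball} and \eqref{eq:transl} follow from \eqref{eq:tele}.
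\end{proof}

\section{Near a convex body}

\begin{proposition}\label{prop:convex}
There is $\kappa_1>0$ such that if $\rho\le\kappa_1^2$, if $(A,B,S)$ is a $\gamma$--near maximizer that is $\kappa_1$--close to a normalized body, and if $\int_A\bx=\int_B\bx$, then $|A\sd B|^2\lesssim\gamma+\rho$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence with $\kappa\to0$ and $\gamma+\rho=o(a^2)$. Then $X\asymp a^2\to0$. Along a subsequence, $K$ converges to a body $K_\infty$, and $a^{-1}(\one_A-\one_B)$ converges weakly to a measure $\nu$ on $\partial K_\infty$. This measure annihilates affine functions. It suffices to show that $\nu=0$. For then $a^{-1}(F-G)*\psi_\sigma\to0$ boundedly, and \eqref{eq:AB} gives $1\lesssim\sqrt\sigma$ for all small $\sigma$.

Fix a unit vector, and let $s$ be the corresponding coordinate. Let $m_A(s)$ be the measure of the slice $A(s)$ of $A$ at level $s$, and let $\mu_A(s)=\int_{-\infty}^sm_A$. Fix $[s_-,s_+]$ in the interior of the projection of $K_\infty$; constants may now depend on it. Near this interval $m_A$ and $m_B$ converge uniformly to $m_{K_\infty}\asymp1$. Define $s'_\pm=s_\pm+O(a)$ by $\mu_B(s'_\pm)=\mu_A(s_\pm)$.

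Cut $A$ at $s_\pm$, $B$ at $s'_\pm$, and $S$ at $ps_\pm+qs'_\pm$. Then $\cF_t$ is at least the sum of its values on the three resulting triples. Let $m=\mu_A(s_+)-\mu_A(s_-)$. Applying Lemma~\ref{lem:balls} to the two outer triples, we find that the middle one satisfies
\begin{equation}\label{eq:mid}
\cF_t^{\rm mid}\le t\big(m+C\gamma+C\rho\big).
\end{equation}

Let $\vartheta(\xi)$ be the multiple of $(1-\xi^2)^2$ with integral $m$ over $[-1,1]$. Let $T_A$ and $T_B$ be the increasing Lipschitz maps from $[-1,1]$ onto $[s_-,s_+]$ and $[s'_-,s'_+]$ with
\[
m_A(T_A)\,T_A'=\vartheta=m_B(T_B)\,T_B' .
\]
For real $|w|\le r$ and $|\xi|\le1-2r$, put
\[
s_1=T_A(\xi+qw),\qquad s_2=T_B(\xi-pw),\qquad s_3=ps_1+qs_2 .
\]
Write $m_1=m_A(s_1)$, $m_2=m_B(s_2)$, $\vartheta_1=\vartheta(\xi+qw)$ and $\vartheta_2=\vartheta(\xi-pw)$, and let dots denote $\partial_\xi$. All the $\vartheta_i$ and $\dot s_i$ are $\asymp\vartheta(\xi)$. The map $(\xi,w)\mapsto(s_1,s_2)$ is injective with Jacobian $\dot s_1\dot s_2$, and $s_3$ increases with $\xi$. Therefore
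\[
\frac{\cF_t^{\rm mid}}t\ge\avg_w\int\dot s_3\,\frac{\cF_{t'}(A(s_1),B(s_2),S(s_3))}{t'}\,d\xi,
\qquad t'=\frac{t\,\dot s_3}{2r\,\dot s_1\dot s_2}\asymp\frac{r^d}\vartheta .
\]
Apply Lemma~\ref{lem:balls} in dimension $n$. Its error term contributes $O(\rho\int\vartheta^{1-2/d})=O(\rho)$. By the arithmetic--geometric mean inequality, its main term is
\[
\Big(\frac{p\vartheta_1}{m_1}+\frac{q\vartheta_2}{m_2}\Big)\big(pm_1^{1/n}+qm_2^{1/n}\big)^n\ge\vartheta_1^p\vartheta_2^q\big(1+c(m_1-m_2)^2\big).
\]
Moreover $\vartheta_1^p\vartheta_2^q\ge p\vartheta_1+q\vartheta_2-C(\sqrt{\vartheta_1}-\sqrt{\vartheta_2})^2$, and $\sqrt\vartheta$ is Lipschitz. Hence $\int\vartheta_1^p\vartheta_2^q\,d\xi\ge m-C\rho$.

Comparison with \eqref{eq:mid} gives some $w$ for which $\int\vartheta(m_1-m_2)^2\,d\xi=o(a^2)$. For this $w$ we have $\int|\dot s_1-\dot s_2|\,d\xi=o(a)$, since $r=o(a)$. So $T_B-T_A=s'_--s_-+o(a)$ uniformly. At $s=T_A(\xi)$,
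\[
\mu_A(s)-\mu_B(s)=\mu_B(T_B(\xi))-\mu_B(s)=(s'_--s_-)\,m_{K_\infty}(s)+o(a).
\]
Thus the distribution function of the marginal of $\nu$ is almost everywhere a constant multiple of $m_{K_\infty}$ on $[s_-,s_+]$. This holds for every such interval, and the distribution function vanishes outside the projection of $K_\infty$. Its integral is $-\int s\,d\nu=0$, so the constant is $0$. All one-dimensional marginals of $\nu$ vanish, and hence $\nu=0$.
\end{proof}

\begin{proposition}\label{prop:global}
Under the hypotheses of Theorem~\ref{thm:second}, $\alpha^2\lesssim\gamma+\rho$ and $\beta^2\lesssim\gamma+\rho$.
\end{proposition}

\begin{proof}
Replacing $\rho$ by $\gamma+\rho$, we may assume that $\gamma\le C\rho$, and that $\rho$ is small. Suppose first that $\beta\le\beta_0$, a small constant. Apply a symmetry, then Lemma~\ref{lem:trim}, and then a small translation that matches the first moments. Propositions~\ref{prop:convex} and \ref{prop:cacc} show that, after changes of measure $O(\rho)$, the sets are uniformly bounded and
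\begin{equation}\label{eq:reg}
|A\sd B|\lesssim r,\qquad|A\sd(A+v)|+|B\sd(B+v)|\lesssim|v|+r .
\end{equation}
In particular $\alpha^2\lesssim\rho$.

We claim that $\beta\le\beta_0$ holds automatically for small $\rho$. If not, Lemma~\ref{lem:flow} produces a sequence with $\rho\to0$, $\gamma\le C\rho$ and $\beta=\beta_0$. By \eqref{eq:reg} and the Kolmogorov--Riesz theorem, along a subsequence $A$ and $B$ converge in $L^1$ to one set $A_\infty$. For fixed $s>0$, eventually $\Lambda_s/s\le\Lambda_t/t\le\omega+o(1)$. Hence the open set $O=\{\phi_{A_\infty,A_\infty}>0\}$ has measure at most $\omega$.

This set contains $px+qy$ for all density points $x,y$ of $A_\infty$. So $O=A_\infty$ up to a null set, every point of $O$ is a density point, and $pO+qO\subset O$. An open set with the last property is convex. Thus $\beta\to0$, a contradiction.

It remains to bound $\beta$. Let $A^\flat$ be the set of $x$ such that $x+qw\in A$ for more than two thirds of all $w\in r\bb$. Define $B^\flat$ likewise, using $y-pw$. By \eqref{eq:reg}, $|A\sd A^\flat|+|B\sd B^\flat|\lesssim r$. On $pA^\flat+qB^\flat$ we have $\phi_{A,B}\ge\frac13|r\bb|\ge t$. Hence $|pA^\flat+qB^\flat|\le\Lambda_t/t\le\omega+C\rho$. Shrink one of the two sets so that their measures agree.

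By \cite[Theorem 1.4]{FHT}, if $|A'|=|B'|$ and $|pA'+qB'|\le(1+\varepsilon)|A'|$ with $\varepsilon$ small, then the convex hull of $A'$ has measure at most $(1+C\varepsilon)|A'|$. Here $\varepsilon\lesssim r$, so $\beta\lesssim r$.
\end{proof}

\section{Near the ball}

\begin{proposition}\label{prop:ball}
There is $\eta_0>0$ such that if $(A,B,S)$ is a $\gamma$--near maximizer with $|A|=|B|=\omega$, if $\rho\le\eta_0$, and if $\eta=\delta(A)+\alpha/\sqrt\rho\le\eta_0$, then $\rho\eta^2\lesssim\gamma$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence with $\rho\to0$, $\eta\to0$ and $\gamma=o(\rho\eta^2)$.

\emph{Step 1: balancing.}
By a symmetry and Lemma~\ref{lem:trim}, we may assume that the triples are $\kappa$--close to $\bb$, with $\rho\le\kappa^2\to0$, and that $a=o(r)$. Then $X=o(\rho)$. Translate $B$ by $o(r)$, and $S$ accordingly, so that $A$ and $B$ have the same centroid. By \eqref{eq:transl}, still $a=o(r)$. Apply a common measure preserving affine map, within $O(\kappa)$ of the identity, that moves this centroid to $0$ and makes the inertia matrix of $A$ scalar. These operations only multiply $\kappa$ by a constant.

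Redefine $\eta=b+a/\sqrt\rho$. This is at least the old value minus $O(\gamma/\sqrt\rho)$. So we still have $\eta\to0$ and $\gamma=o(\rho\eta^2)$, and now $X\asymp\rho\eta^2$. Along a subsequence,
\[
\frac{\one_A-\one_\bb}\eta\rightharpoonup\nu_1,\qquad\frac{\one_A-\one_B}{r\eta}\rightharpoonup\nu_2,
\]
where $\nu_1,\nu_2$ are measures on $S^{d-1}$. The first annihilates spherical harmonics of degree at most $2$, and the second those of degree at most $1$. It suffices to show that $\nu_1=\nu_2=0$. For then \eqref{eq:AB} and \eqref{eq:Aball} give $\eta\lesssim(o(1)+\sqrt\sigma)\eta$ for all small $\sigma$.

\emph{Step 2: Steiner symmetrization.}
Let superscripts $\pm$ refer to the directions $\pm u$. Steiner symmetrization of the three sets in the direction $u$ lowers $\cF_t$ by $O(\gamma t)$ at most, by Lemma~\ref{lem:balls}. By Riesz's inequality, it does not increase the contribution to $N$ of any triple of full fibers.

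For $z\in D_{3R_0}$ and $|w|\le r$, this contribution is at least $\frac12pq\big((\ell^+)_+^2+(\ell^-)_+^2\big)$ before symmetrization, by Lemma~\ref{lem:1d}. Afterwards it equals $pq\big(\frac12(\ell^++\ell^-)\big)_+^2$. Let $\mathfrak g\ge0$ be the difference of these two expressions. Then $\iint\mathfrak g\,dw\,dz\lesssim\gamma t$.

If $\ell^+,\ell^-\ge0$, then $\mathfrak g=\frac14pq(\ell^+-\ell^-)^2$. If not, then $e^++e^-\gtrsim\rho^2$, and \eqref{eq:near} gives $|U^+|+|U^-|\lesssim(e^++e^-)/\rho$. In both cases
\[
|U^+-U^-|\lesssim\sqrt{\mathfrak g}+(e^++e^-)/\rho .
\]
By Proposition~\ref{prop:cacc},
\begin{equation}\label{eq:odd}
\int\avg_{|w|\le r}\int_{D_{3R_0}}|U^+-U^-|\,dz\,du\lesssim\sqrt{\rho\gamma}+X=o(\rho\eta).
\end{equation}

\emph{Step 3: passage to the limit.}
Let $\Pi_u\nu$ be the image of $\operatorname{sign}(\bx\cdot u)\,\nu$ under orthogonal projection onto $u^\perp$. Put $F^o=F^+-F^-=\Pi_u(\one_A-\one_\bb)$, and define $G^o$ likewise. Let $\chi$ be smooth on $\R^d$ and supported in $\{|\bx|<R_0\}$. Moving the translations onto $\chi$, we have
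\begin{multline*}
\int(U^+-U^-)\chi\,dz=c(u)-pq\int(F^o-G^o)\,w\cdot\nabla\chi\\
+\frac{pq}2\int(qF^o+pG^o)\,(w\cdot\nabla)^2\chi+O(r^3\eta),
\end{multline*}
with $c(u)$ independent of $w$. Divide by $r^2\eta$, and regard the main terms as a quadratic polynomial in $w/r$. By \eqref{eq:odd}, its coefficients tend to $0$ in $L^1(du)$. Note that $(\one_A-\one_B)/\eta\to0$ in $L^1$. Hence for $w\in u^\perp$,
\[
\int w\cdot\nabla\chi\,d\Pi_u\nu_2=0=\int(w\cdot\nabla)^2\chi\,d\Pi_u\nu_1 .
\]
This holds for almost every $u$, and then for every $u$ by continuity. So in the interior of $D_{R_0}$, the measure $\Pi_u\nu_2$ has constant density and $\Pi_u\nu_1$ has affine density.

\emph{Step 4: spherical harmonics.}
Each of these two conditions, imposed for all $u$, defines a weakly closed $O(d)$--invariant space of measures. Such a space contains the harmonic components of its elements. By irreducibility, if it contains one nonzero harmonic of degree $j$, then it contains $\operatorname{Im}(\bx_1+i\bx_d)^j$.

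Take $u$ to be the last coordinate vector. The image of this harmonic under $\Pi_u$ has density $2\sin(j\theta)/\sin\theta$ at the point $(\cos\theta,0,\dots,0)$. That is a polynomial in $\cos\theta$ of degree exactly $j-1$. So $\nu_2$ has no components of degree above $1$, and $\nu_1$ has none of degree above $2$. By Step 1, both measures vanish.
\end{proof}

\section{Final steps}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
The bound for $\beta$ is in Proposition~\ref{prop:global}. Let $\rho_0\le\eta_0$ be small, and put $\eta=\delta(A)+\alpha/\sqrt\rho$. We claim that
\begin{equation}\label{eq:final}
\alpha^2+\rho\,\delta(A)^2\lesssim\gamma .
\end{equation}
If $\eta\le\eta_0$, this is Proposition~\ref{prop:ball}. Suppose $\eta>\eta_0$. Along the path of Lemma~\ref{lem:flow}, the triple remains a $\gamma$--near maximizer, and $\eta$ moves continuously to $0$. At a time when $\eta=\eta_0$, Proposition~\ref{prop:ball} gives $\rho\lesssim\gamma$. For the original triple, $\delta(A)\le2\omega$, and Proposition~\ref{prop:global} gives $\alpha^2\lesssim\gamma+\rho\lesssim\gamma$. This proves \eqref{eq:final}, and with it \eqref{eq:second}.

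It remains to locate $S$. Since $|S|\le\omega+\gamma$, we have $\delta(A,B,S)\lesssim1$, so we may assume that $\gamma/\rho$ is small. By \eqref{eq:final}, after a symmetry,
\[
|A\sd\bb|+|B\sd\bb|\lesssim\sqrt{\gamma/\rho}.
\]
Apply Lemma~\ref{lem:trim} with $K=\bb$ and $\kappa=\kappa_0$. The last assertion of Proposition~\ref{prop:cacc} then gives $|S\sd\bb_\rho|\lesssim\sqrt{\gamma/\rho}$. Hence $\rho\,\delta(A,B,S)^2\lesssim\gamma$.
\end{proof}

\end{document}
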